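# The reaping number can have countable cofinality

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that every uncountable cardinal is a possible value of the reaping number $\mathfrak r$. In particular, $\mathfrak r=\aleph_\omega<\mathfrak r_\sigma=\aleph_{\omega+1}$ is consistent relative to ZFC. This answers Miller's question whether $\mathfrak r$ can have countable cofinality, and Vojtáš's question whether $\mathfrak r=\mathfrak r_\sigma$. The forcing is ccc, and it also makes the gap between $\mathfrak r$ and the ultrafilter number arbitrarily large.

## 1. Introduction

A set $X\subseteq\omega$ *splits* an infinite set $A$ if both $A\cap X$ and $A\setminus X$ are infinite. The *reaping number* $\mathfrak r$ is the least size of a family $\mathcal R\subseteq[\omega]^\omega$ such that no single set splits all members of $\mathcal R$. The cardinal $\mathfrak r_\sigma$ is the least size of a family $\mathcal R\subseteq[\omega]^\omega$ such that, for any countably many sets, some member of $\mathcal R$ is split by none of them. See [Bl] for the other cardinal characteristics used below.

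Balcar and Simon [BaS] proved that $\mathfrak r$ is the least $\pi$-character of a point of $\omega^*$. Dow, Steprāns and Watson [DSW] studied the variants of $\mathfrak r$ defined by finite partitions of a Boolean algebra. They showed that these take at most two, consecutive, values, and Laflamme [L] completed their classification. For $\mathcal P(\omega)/\mathrm{fin}$ all the finite variants equal $\mathfrak r$. Two questions about the passage from finite to countable remained.

* (Vojtáš [V].) Is $\mathfrak r=\mathfrak r_\sigma$?
* (Miller [M].) Can $\mathfrak r$ have countable cofinality?

Clearly $\mathfrak r\le\mathfrak r_\sigma$. Also $\operatorname{cf}(\mathfrak r_\sigma)>\omega$, because countably many countable families of splitting sets can be merged into one. So $\operatorname{cf}(\mathfrak r)=\omega$ implies $\mathfrak r<\mathfrak r_\sigma$.

**Previous results.** To my knowledge both questions have remained open; see [Br1], [Bl] and [FS]. The known results restrict a possible counterexample. Aubrey [A] proved that $\mathfrak r\ge\min\{\mathfrak d,\mathfrak u\}$ and $\min\{\mathfrak d,\mathfrak r\}=\min\{\mathfrak d,\mathfrak r_\sigma\}$. Shelah [S2] gave a direct proof that $\mathfrak r<\mathfrak d$ implies $\operatorname{cf}(\mathfrak r)>\omega$. Since $\operatorname{cf}(\mathfrak u)>\omega$, a model of $\operatorname{cf}(\mathfrak r)=\omega$ must satisfy $\mathfrak r<\mathfrak u$. Goldstern and Shelah [GS] obtained that inequality with $\mathfrak r=\aleph_1$ and $\mathfrak u=\mathfrak c=\aleph_2$. Countable cofinality is known to be possible for $\operatorname{cov}(\mathcal N)$ (Shelah [S1]) and for $\mathfrak a$ (Brendle [Br2]).

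We answer both questions.

**Main Theorem.** *Assume GCH. Let $\lambda$ be any uncountable cardinal and let $\theta\ge\lambda$ be regular. There is a ccc forcing extension in which*
$$\operatorname{cof}(\mathcal M)=\aleph_1,\qquad \mathfrak r=\lambda,\qquad \mathfrak u=\mathfrak i=\mathfrak c=\theta,$$
*and*
$$\mathfrak r_\sigma=\begin{cases}\lambda^+&\text{if }\operatorname{cf}\lambda=\omega,\\ \lambda&\text{otherwise.}\end{cases}$$

**Corollary.** *If ZFC is consistent, then so is ZFC $+\ \mathfrak r=\aleph_\omega<\mathfrak r_\sigma$. In particular, the least $\pi$-character of a point of $\omega^*$ can be $\aleph_\omega$.*

**Outline.** We use finite support iterations of length $\omega_1$. Each step adds $\lambda$ sets that no earlier real splits simultaneously, so every such iteration forces $\mathfrak r\le\lambda$. The main work is Theorem 6.1. Given an iteration and fewer than $\lambda$ ultrafilters in its final model, we enlarge the iteration so that one new real splits every member of those ultrafilters. Doing this $\theta$ times gives the model.

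The new real must itself be reaped at each later step, so it becomes almost constant on many old sets. We keep track of these sets with an increasing sequence of countable locally compact spaces. At each step there are $\lambda$ ways to continue the sequence. Each ultrafilter rules out only countably many of them, and this count does not depend on the cofinality of $\lambda$.

Chains of iterations come from the matrix iterations of Blass and Shelah [BlS]; see also [BF]. The rank arguments descend from Baumgartner and Dordal [BD] and from their versions for Laver forcing with a filter, as in [BH]. The spaces are built by attaching limit points in the manner of Ostaszewski [O], and the counting argument is that of an Ulam matrix.

**Conventions.** Stronger conditions are smaller. $\operatorname{Fn}(I,2)$ is the poset of finite partial functions from $I$ to $2$, and $P\lessdot P'$ means that $P$ is a complete suborder of $P'$. In Sections 2–6 we fix a ground model $V$ and an uncountable cardinal $\lambda\le\mathfrak c^V$. The letters $M\subseteq M'$ denote generic extensions of $V$.

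## 2. The single forcing

Fix in $V$ sets $D_{k,\xi}\subseteq\omega$, for $k<\omega$ and $\xi<\lambda$, such that:

* **(D1)** $D_{k,\xi}\cap D_{k,\xi'}$ is finite whenever $\xi\ne\xi'$;
* **(D2)** $A_\eta=\bigcap_{k<|\eta|}D_{k,\eta(k)}$ is infinite for every $\eta\in\lambda^{<\omega}$ (with $A_\emptyset=\omega$).

To obtain them, take distinct reals $w_\xi\in2^\omega$ and identify $\omega$ with the set of finite square $0$–$1$ matrices. Let $D_{k,\xi}$ consist of the $n\times n$ matrices, $n>k$, whose row $k$ is $w_\xi\restriction n$.

For a set $I$ put $\mathbb S_I=\operatorname{Fn}(I,2)\times\lambda^{<\omega}$. The second factor adds a surjection $\dot x:\omega\to\lambda$. This poset is used only to define filters; it will not be an iterand.

**Definition.** A *guide* in $M$ is a pair $(I,\dot U)\in M$, where $\dot U$ is an $\mathbb S_I$-name for an ultrafilter on the Boolean algebra $\mathcal P(\omega)\cap M$ that contains all cofinite sets and all the sets $D_{k,\dot x(k)}$.

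Guides exist by (D2). Given a guide and $p\in\operatorname{Fn}(I,2)$, define in $M$ the filter
$$F_p=\{X\subseteq\omega:(p,\emptyset)\Vdash X\in\dot U\}.$$
If $q\supseteq p$ then $F_q\supseteq F_p$. A set is *positive* for a filter if it meets every member of the filter. Thus $Y\in M$ is $F_p$-positive exactly when some extension of $(p,\emptyset)$ forces $Y\in\dot U$.

Let $\mathrm{Seq}$ be the tree of strictly increasing finite sequences of natural numbers. For $t\in\mathrm{Seq}$ put
$$F_{p,t}=\begin{cases}\text{the cofinite filter}&\text{if }|t|\text{ is even},\\ F_p&\text{if }|t|\text{ is odd}.\end{cases}$$
A *$p$-tree with stem $s$* is a subtree $T\subseteq\mathrm{Seq}$ such that $s\in T$, every node of $T$ is comparable with $s$, and
$$\{n:t^\frown n\in T\}\in F_{p,t}\qquad\text{whenever }s\subseteq t\in T.$$

The forcing $\mathbb L=\mathbb L(I,\dot U)$ consists of the pairs $(p,T)\in M$ with $p\in\operatorname{Fn}(I,2)$ and $T$ a $p$-tree. We put $(q,S)\le(p,T)$ if $q\supseteq p$ and $S\subseteq T$.

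Two conditions $(p,T)$ and $(q,S)$ are compatible if and only if $p\cup q$ is a function, the stems are comparable, and the longer stem lies in both trees. In that case $(p\cup q,T\cap S)$ is a common extension. In particular $\mathbb L$ is ccc.

The union of the stems in the generic filter is an increasing function $\ell\in\omega^\omega$, which dominates $\omega^\omega\cap M$. Put
$$R_\eta=A_\eta\cap\{\ell(2i+1):i<\omega\}\qquad(\eta\in\lambda^{<\omega}).$$

**Lemma 2.1.** *Each $R_\eta$ is infinite. For each $X\in\mathcal P(\omega)\cap M$, the set of $\eta$ such that $X$ does not split $R_\eta$ is dense in $\lambda^{<\omega}$.*

*Proof.* The condition $(p,\eta)$ forces $A_\eta\in\dot U$. So $A_\eta$ is $F_p$-positive for every $p$, and $R_\eta$ is infinite by genericity.

Given $(p,T)$ and $\eta_0$, choose $(q,\eta)\le(p,\eta_0)$ and $X'\in\{X,\omega\setminus X\}$ with $(q,\eta)\Vdash X'\in\dot U$. By (D1), it is forced that $A_\eta\notin\dot U$ if $\eta\not\subseteq\dot x$. Hence $X'\cup(\omega\setminus A_\eta)\in F_q$. Prune $T$ to a $q$-tree $S$ in which all odd-indexed entries beyond the stem lie in this set. Then $(q,S)$ forces $R_\eta\subseteq^*X'$. ∎

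**Lemma 2.2.** *Work in $M$. Let $(p,T)\in\mathbb L$ have stem $s$, and let $E\subseteq\mathrm{Seq}$. Suppose that:*

1. *the conditions with stem in $E$ are dense below $(p,T)$;*
2. *$t\in E$ whenever $t\supseteq s$ and $\{n:t^\frown n\in E\}$ is $F_{p,t}$-positive.*

*Then $s\in E$.*

*Proof.* Suppose not. Let $S$ consist of the $t\in T$ for which no $u$ with $s\subseteq u\subseteq t$ belongs to $E$. By (2), $S$ is a $p$-tree with stem $s$. No extension of $(p,S)$ has its stem in $E$, contrary to (1). ∎

Let $M\subseteq M'$. A guide $(I',\dot U')$ in $M'$ *extends* a guide $(I,\dot U)$ in $M$ if $I\subseteq I'$ and $\mathbb S_{I'}$ forces over $M'$ that $\dot U\subseteq\dot U'$. Here $\dot U$ is evaluated by the induced $\mathbb S_I$-generic filter. We use primes for the objects defined in $M'$ from the larger guide. Since $\dot U'\cap M=\dot U$ is forced,
$$F'_{p'}\cap M=F_{p'\restriction I}\qquad\text{for all }p'\in\operatorname{Fn}(I',2).\tag{2.1}$$

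**Lemma 2.3.** *In this situation $\mathbb L\subseteq\mathbb L'$, the inclusion preserves order and incompatibility, and every dense subset of $\mathbb L$ in $M$ is predense in $\mathbb L'$.*

*Proof.* The first two assertions follow from (2.1) and the description of compatibility.

Let $\mathcal D\in M$ be dense in $\mathbb L$. Let $(p',T')\in\mathbb L'$ have stem $s$, and put $p=p'\restriction I$. In $M$, let $E_0$ be the set of stems $t\supseteq s$ of conditions $(q,S)\in\mathcal D$ with $q\supseteq p$. Close $E_0$ under rule (2) of Lemma 2.2, by transfinite recursion, to obtain $E$. That lemma, applied to the full tree with stem $s$, gives $s\in E$.

By (2.1), an $F_{p,t}$-positive set from $M$ is $F'_{p',t}$-positive. Induction on the stage at which a node enters $E$ now shows that every $t\in E\cap T'$ has an extension in $E_0\cap T'$. Apply this to $s$. The resulting condition $(q,S)\in\mathcal D$ is compatible with $(p',T')$. ∎

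## 3. Iterations

A *guided iteration* is a finite support iteration $\mathbf P=\langle P_\alpha:\alpha\le\omega_1\rangle$ whose iterand at $\alpha$ is $\mathbb L(I_\alpha,\dot U_\alpha)$. Here $I_\alpha\in V$, and $(I_\alpha,\dot U_\alpha)$ is a guide in the $P_\alpha$-extension, given by a fixed $P_\alpha$-name. We write $G_\alpha$ for the $P_\alpha$-generic filter, $M_\alpha=V[G_\alpha]$, and $\ell_\alpha$ for the function added at step $\alpha$.

We use the following dense set of conditions. A condition is a finite partial function whose value at $\alpha$ is a pair $(q,\dot T)$. The first entry is an actual member of $\operatorname{Fn}(I_\alpha,2)$. The second is a nice $P_\alpha$-name that the trivial condition forces to be a $q$-tree.

Each $P_\alpha$ is ccc, and each real of $M_{\omega_1}$ lies in some $M_\alpha$ with $\alpha<\omega_1$.

Write $\mathbf P\preceq\mathbf P'$ if, for each $\alpha<\omega_1$, we have $P_\alpha\lessdot P'_\alpha$ and $P'_\alpha$ forces that the guide of $\mathbf P'$ at $\alpha$ extends that of $\mathbf P$. This relation is transitive.

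We use two standard facts about a pair of finite support iterations (see [BlS], [BF]).

* Suppose $P_\alpha\lessdot P'_\alpha$, and $P'_\alpha$ forces that the two iterands at $\alpha$ satisfy the conclusion of Lemma 2.3. Then $P_{\alpha+1}\lessdot P'_{\alpha+1}$.
* If this holds at every $\alpha$ below a limit ordinal $\delta$, then $P_\delta\lessdot P'_\delta$.

So to construct an extension of $\mathbf P$, it suffices to extend its guides one after another. The relations $P_\alpha\lessdot P'_\alpha$, for all $\alpha\le\omega_1$, then follow.

**Lemma 3.1.** *Every $\preceq$-increasing sequence $\langle\mathbf P^\beta:\beta<\delta\rangle$ of limit length has an upper bound $\mathbf P^\delta$ with $I^\delta_\alpha=\bigcup_{\beta<\delta}I^\beta_\alpha$. If $\operatorname{cf}\delta>\omega$, then $P^\delta_\alpha=\bigcup_{\beta<\delta}P^\beta_\alpha$ for all $\alpha\le\omega_1$.*

*Proof.* Suppose $P^\delta_\alpha$ has been defined. In an $\mathbb S_{I^\delta_\alpha}$-extension of $M^\delta_\alpha$, the ultrafilters $U^\beta_\alpha$, $\beta<\delta$, form an increasing chain. Their union extends to an ultrafilter on $\mathcal P(\omega)\cap M^\delta_\alpha$. Let $\dot U^\delta_\alpha$ name such an ultrafilter.

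The last assertion follows by induction on $\alpha$. Limit steps are immediate. At a successor step, a pair $(q,\dot T)$ mentions finitely many indices and countably many conditions of $P^\delta_\alpha$. These all belong to a single $\mathbf P^\beta$. By (2.1) and $P^\beta_\alpha\lessdot P^\delta_\alpha$, the poset $P^\beta_\alpha$ already forces that $\dot T$ is a $q$-tree. ∎

## 4. Faithful colourings

A *graded space* is a pair $(\Omega,h)$, where $\Omega$ is a countable Hausdorff space and every fibre of $h:\Omega\to\omega$ is compact and open. The fibres, and $\Omega$ itself, may be empty. Let $\Omega^*=\Omega\cup\{\infty\}$ be the one-point compactification, and put $h(\infty)=\infty$. The sets $\{m\in\Omega^*:h(m)\ge n\}$ form a neighbourhood base at $\infty$.

By the Mazurkiewicz–Sierpiński theorem, a nonempty countable compact Hausdorff space is homeomorphic to a countable successor ordinal. It is therefore metrizable and zero-dimensional. It also stays compact in every larger model, where we use the old topology as a base. This has three consequences.

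* A graded space in $M$ remains a graded space in larger models.
* For $X\subseteq(\Omega^*)^r$ in $M$, membership in the closure of $X$ is absolute.
* If $U$ is an ultrafilter on $\mathcal P(\omega)\cap M$ in a larger model, then each $f:\omega\to\Omega^*$ in $M$ has a unique limit $\lim_Uf\in\Omega^*$.

Let $\chi:\Omega\to2$ be a colouring. Let $1\le r<\omega$, $\bar e\in2^r$ and $J\subseteq r$. A tuple $\bar m\in(\Omega^*)^r$

* *matches* $\bar e$ if $\chi(m_j)=e_j$ whenever $m_j\ne\infty$;
* is *$(J,\bar e)$-consistent* if $e_j=e_{j'}$ whenever $j,j'\in J$ and $h(m_j)=h(m_{j'})\ne\infty$.

Consistency does not depend on $\chi$.

**Definition.** Let $(\Omega,h)\in M$. A colouring $\chi:\Omega\to2$ in a larger model is *faithful over $M$* if the following holds. Suppose that $\bar e\in2^r$, $\bar y\in(\Omega^*)^r$, and $X\in M$ is a subset of $(\Omega^*)^r$, and that:

* **(F1)** $\bar y$ is in the closure of $X$;
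* **(F2)** every member of $X$ is $(\{j:y_j=\infty\},\bar e)$-consistent;
* **(F3)** $\bar y$ matches $\bar e$.

Then some member of $X$ matches $\bar e$.

Informally, coordinates approaching a point of $\Omega$ can be given the colour of that point. Coordinates approaching $\infty$ can be given any colours that are constant on fibres.

**Lemma 4.1.** *Let $\chi$ be faithful over $M$, and let $A\in M$ be a subset of $\Omega$ on which $h$ is unbounded. Then $\chi$ takes each value infinitely often on $A$.*

*Proof.* Apply the definition with $r=1$ and $y_0=\infty$ to each cofinite subset of $A$. ∎

## 5. Preserving faithfulness in one step

For $\xi<\lambda$ define
$$\mu_\xi(n)=\min\bigl(\{k:n\in D_{k,\xi}\}\cup\{n\}\bigr).$$
Then
$$\mu_\xi\le k\text{ on }D_{k,\xi},\qquad\mu_\xi^{-1}\{k\}\subseteq D_{k,\xi}\cup\{k\}.\tag{5.1}$$

Fix a guide $(I,\dot U)$ and a graded space $(\Omega,h)$ in $M$. Fix $\xi<\lambda$ and write $\mu=\mu_\xi$. For a finite or infinite increasing sequence $t$ and $m\in\Omega$, let
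$$i_t(m)=\max\bigl(\{0\}\cup\{i:2i\in\operatorname{dom}t\text{ and }t(2i)\le h(m)\}\bigr).$$

In an $\mathbb L$-extension $M[G]$, put $O_i=\{m\in\Omega:i_\ell(m)=i\}$. These sets partition $\Omega$, and each is a finite union of fibres of $h$. Take new points $v_k$, $k<\omega$, and define
$$\Omega^+=\Omega\cup\{v_k:k<\omega\},\qquad h^+(v_k)=k,\qquad h^+(m)=\mu(\ell(2i+1))\ \text{ for }m\in O_i.$$
Declare $\Omega$ an open subspace of $\Omega^+$. The basic neighbourhoods of $v_k$ are the sets $(h^+)^{-1}\{k\}\setminus\bigcup_{i<n}O_i$ for $n<\omega$. Then $(\Omega^+,h^+)$ is a graded space in $M[G]$, and we take its underlying set to be in $M$.

Thus the even-indexed entries of $\ell$ cut $\Omega$ into blocks, and the odd-indexed entries assign the blocks to the new points.

**Proposition 5.1.** *Let $\chi\in M'$ be a colouring of $(\Omega,h)$ that is faithful over $M$. Let $I'$ be the disjoint union of $I$ and a copy of $\omega$. There is a guide $(I',\dot U')$ in $M'$ extending $(I,\dot U)$ with the following property.*

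*Let $G'$ be $\mathbb L'$-generic over $M'$, let $G=G'\cap\mathbb L$, and let $z\in2^\omega$ be the generic function on $I'\setminus I$. Extend $\chi$ to $\Omega^+$ by $\chi^+(v_k)=z(k)$. Then $\chi^+$ is faithful over $M[G]$.*

*Proof.* We identify $I'\setminus I$ with $\omega$.

**Step 1: the new guide.** Work in an $\mathbb S_{I'}$-extension of $M'$. Let $U$ and $x$ be the values of $\dot U$ and $\dot x$, and let $\tilde z$ be the generic function on $I'\setminus I$.

Since $x$ is onto $\lambda$, some $D_{k,\xi}$ belongs to $U$. By (5.1), $\mu$ has a constant value $k^*$ on some member of $U$. For $f:\omega\to\Omega^*$ in $M$ put
$$e(f)=\begin{cases}\chi(\lim_Uf)&\text{if }\lim_Uf\in\Omega,\\ \tilde z(k^*)&\text{if }\lim_Uf=\infty,\end{cases}$$
$$Z_f=\{n:f(n)=\infty\text{ or }\chi(f(n))=e(f)\}.$$
Each $Z_f$ belongs to $M'$.

Given $Y\in U$ and $f_0,\dots,f_{r-1}$, apply faithfulness to $X=\{(f_j(n))_{j<r}:n\in Y\}$, with $y_j=\lim_Uf_j$ and $e_j=e(f_j)$. Condition (F2) holds because all coordinates with limit $\infty$ have the same $e_j$. We obtain $Y\cap\bigcap_{j<r}Z_{f_j}\ne\emptyset$.

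Hence some ultrafilter on $\mathcal P(\omega)\cap M'$ includes $U$ and contains every $Z_f$. Let $\dot U'$ name one.

**Step 2: setting up the verification.** Suppose that $\bar e$, $\bar y$ and $X\in M[G]$ satisfy (F1)–(F3) for $(\Omega^+,h^+)$ and $\chi^+$, but no member of $X$ matches $\bar e$.

Take an $\mathbb L$-name $\dot X\in M$ for $X$ and a condition $(p_0,T_0)\in G$ that forces (F1) and (F2) over $M$. Take $(p',T')\in G'$ below $(p_0,T_0)$ forcing that no member of $\dot X$ matches $\bar e$. Write
$$s=\operatorname{stem}(T'),\qquad p=p'\restriction I,\qquad\sigma=p'\restriction(I'\setminus I).$$
By (F3), we may assume that
$$y_j=v_k\quad\Longrightarrow\quad k\in\operatorname{dom}\sigma\text{ and }\sigma(k)=e_j.\tag{5.2}$$
Let $T$ consist of the nodes of $T_0$ comparable with $s$. Then $(p,T)\in\mathbb L$ has stem $s$ and extends $(p_0,T_0)$.

For a tuple $\bar w$ from $(\Omega^+)^*$, let $\bar w^\circ$ be the result of replacing each entry outside $\Omega$ by $\infty$. Put $J=\{j:y_j\notin\Omega\}$. For each $j\notin J$, fix in $M$ a decreasing neighbourhood base $\langle N^d_j:d<\omega\rangle$ at $y_j$ consisting of compact open subsets of $\Omega$.

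The notions of admissible pair, basic pair and limit, and the sets $\mathcal V_d$ below, are all defined in $M$. They use the finite objects $s,p,\sigma,\bar e,\bar y$, but neither $\chi$ nor $T'$.

Fix $d<\omega$. A pair $(t,\bar m)$, with $s\subseteq t\in\mathrm{Seq}$ and $\bar m\in(\Omega^*)^r$, is *admissible* if

* **(A0)** $m_j\in N^d_j$ for all $j\notin J$,

and, for every $j\in J$ with $m_j\in\Omega$, writing $i=i_t(m_j)$:

* **(A1)** $i>|s|$;
* **(A2)** if $2i+1<|t|$ and $k=\mu(t(2i+1))\in\operatorname{dom}\sigma$, then $e_j=\sigma(k)$;
* **(A3)** if $j'\in J$, $m_{j'}\in\Omega$ and $i_t(m_{j'})=i$, then $e_{j'}=e_j$.

An admissible pair $(t,\bar m)$ is *basic* if there are a condition $(q,S)\le(p,T)$ in $\mathbb L$ with stem $t$, a tuple $\bar w$, and $\sigma'\supseteq\sigma$ in $\operatorname{Fn}(\omega,2)$ such that
$$(q,S)\Vdash\bar w\in\dot X,\qquad\bar w^\circ=\bar m,\qquad\sigma'(k)=e_j\text{ whenever }w_j=v_k.$$

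**Claim 1.** *If $(t,\bar m)$ is basic and $t\in T'$, then $\bar m$ does not match $\bar e$.*

Otherwise $(q\cup\sigma',S\cap T')$ is a condition of $\mathbb L'$ extending both $(p',T')$ and $(q,S)$. It forces that $\bar w$ belongs to $\dot X$ and matches $\bar e$. This contradicts the choice of $(p',T')$.

**Claim 2.** *The conditions of $\mathbb L$ whose stem is the first coordinate of a basic pair are dense below $(p,T)$.*

Let $H$ be $\mathbb L$-generic over $M$ and contain a given extension of $(p,T)$. Compute $\ell$, $O_i$ and $h^+$ in $M[H]$. By (F1), there is $\bar w\in\dot X[H]$ so close to $\bar y$ that:

* $w_j\in N^d_j$ for $j\notin J$;
* $w_j\notin O_0\cup\dots\cup O_{|s|}$ for $j\in J$;
* $h^+(w_j)=k$ if $y_j=v_k$;
* $h^+(w_j)\notin\operatorname{dom}\sigma$ if $y_j=\infty$.

Then
$$\sigma'=\sigma\cup\{(h^+(w_j),e_j):j\in J,\ w_j\ne\infty\}$$
is a function. Indeed, coordinates with $y_j=v_k$ contribute nothing new, by (5.2). Coordinates with $y_j=\infty$ contribute only outside $\operatorname{dom}\sigma$, and they agree with one another by (F2).

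For every sufficiently long initial segment $t$ of $\ell$, we have $i_t(w_j)=i_\ell(w_j)$ whenever $w_j\in\Omega$. For such $t$ the pair $(t,\bar w^\circ)$ is admissible. The first two items above give (A0) and (A1), and the fact that $\sigma'$ is a function gives (A2) and (A3). Now take a condition in $H$, below the given one, that forces $\bar w\in\dot X$ and has a sufficiently long stem. This proves Claim 2.

**Step 3: limits of admissible pairs.** Let $t\supseteq s$. Let $Y\subseteq\omega$ and $\bar f=(f_j)_{j<r}:Y\to(\Omega^*)^r$ belong to $M$. Extend each $f_j$ by the value $\infty$ outside $Y$. Call $\bar m$ a *limit of $(Y,\bar f)$ at $t$* if one of the following holds in $M$:

* $|t|$ is even, and $\bar f$ converges to $\bar m$ along some infinite $Y_0\subseteq Y$;
* $|t|$ is odd, and some $(q,\eta)\le(p,\emptyset)$ in $\mathbb S_I$ forces that $Y\in\dot U$ and $\lim_{\dot U}f_j=m_j$ for all $j$.

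By compactness, a limit exists whenever $Y$ is $F_{p,t}$-positive.

**Claim 3.** *Suppose that $(t^\frown n,\bar f(n))$ is admissible for every $n\in Y$, and that $\bar m$ is a limit of $(Y,\bar f)$ at $t$. Then $(t,\bar m)$ is admissible. If moreover $\bar m$ matches $\bar e$, then*
$$B=\{n\in Y:\bar f(n)\text{ matches }\bar e\}$$
*is $F'_{p',t}$-positive.*

Every neighbourhood of $\bar m$ contains $\bar f(n)$ for infinitely many $n\in Y$. Since $N^d_j$ is closed in $\Omega^*$, (A0) holds. Choose $n\in Y$ such that $h(f_j(n))=h(m_j)<n$ for all $j$ with $m_j\in\Omega$. For these $j$ we have $i_{t^\frown n}(f_j(n))=i_t(m_j)$. So $(t,\bar m)$ inherits (A1)–(A3) from $(t^\frown n,\bar f(n))$.

Now suppose that $\bar m$ matches $\bar e$. Let $J_\infty=\{j:m_j=\infty\}$. By (A0), $J_\infty\subseteq J$.

*Suppose $|t|$ is even.* Points in the same fibre of $h$ have the same value of $i_{t^\frown n}$. So by (A3), each $\bar f(n)$ with $n\in Y$ is $(J_\infty,\bar e)$-consistent. Apply the faithfulness of $\chi$ to $\bar m$ and $\{\bar f(n):n\in Y_0,\ n\ge n_0\}$, for each $n_0$. It follows that $B$ is infinite, as required.

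*Suppose $|t|=2i+1$.* Strengthen the witness $(q,\eta)$ in $\mathbb S_I$ so that it decides $k^*$ and decides, for each $j\in J_\infty$, whether $f_j^{-1}[\Omega]\in\dot U$. Let $J_1$ be the set of $j\in J_\infty$ for which the answer is yes. Let $Y_1$ be the set of $n\in Y$ such that
$$\mu(n)=k^*,\qquad f_j(n)=\infty\ \ (j\in J_\infty\setminus J_1),\qquad t(2i)\le h(f_j(n))<\infty\ \ (j\in J_1).$$
Then $(q,\eta)$ forces $Y_1\in\dot U$. In particular $Y_1$ is nonempty.

For $n\in Y_1$ and $j\in J_1$ we have $i_{t^\frown n}(f_j(n))=i$. By (A2) and (A3) for $(t^\frown n,\bar f(n))$, there is $\varepsilon\in2$ such that $e_j=\varepsilon$ for all $j\in J_1$ and $\sigma\cup\{(k^*,\varepsilon)\}$ is a function. The condition
$$\bigl(q\cup\sigma\cup\{(k^*,\varepsilon)\},\ \eta\bigr)\in\mathbb S_{I'}$$
extends $(p',\emptyset)$. It forces $e(f_j)=e_j$ for $j\in J_1$. It also forces this for $j\notin J_\infty$, since $\bar m$ matches $\bar e$. Hence it forces
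$$B\supseteq Y_1\cap\bigcap_{j<r}Z_{f_j}\in\dot U'.$$
So $B$ is $F'_{p'}$-positive. This proves Claim 3.

**Step 4: the rank argument.** In $M$, generate a set $\mathcal V_d$ of pairs by transfinite recursion. Start with the basic pairs. Add $(t,\bar m)$, where $t\supseteq s$, whenever $\bar m$ is a limit at $t$ of some $(Y,\bar f)$ for which all the pairs $(t^\frown n,\bar f(n))$, $n\in Y$, were added earlier. By Claim 3, every member of $\mathcal V_d$ is admissible. We claim that
$$(t,\bar m)\in\mathcal V_d\text{ and }t\in T'\quad\Longrightarrow\quad\bar m\text{ does not match }\bar e.\tag{5.3}$$
Consider a counterexample added at the least possible stage. By Claim 1 it is not basic, so it was obtained as a limit of some $(Y,\bar f)$. The set $B$ of Claim 3 meets $\{n:t^\frown n\in T'\}\in F'_{p',t}$. Any $n$ in the intersection gives an earlier counterexample $(t^\frown n,\bar f(n))$. This proves (5.3).

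The set $E=\{t:\exists\bar m\ (t,\bar m)\in\mathcal V_d\}$ belongs to $M$. It satisfies hypothesis (1) of Lemma 2.2 by Claim 2, and hypothesis (2) because limits exist. Thus $s\in E$.

This holds for every $d$. So we may choose in $M$ a sequence $\langle\bar m^d:d<\omega\rangle$ with $(s,\bar m^d)\in\mathcal V_d$. Since $i_s$ never exceeds $|s|$, (A1) gives $m^d_j=\infty$ for all $j\in J$. In particular each $\bar m^d$ is $(J,\bar e)$-consistent. By (A0), $\bar m^d$ converges to $\bar y^\circ$, which matches $\bar e$ by (F3).

Since $\chi$ is faithful over $M$, some $\bar m^d$ matches $\bar e$. As $s\in T'$, this contradicts (5.3). ∎

## 6. Splitting fewer than $\lambda$ ultrafilters

**Theorem 6.1.** *Let $\mathbf P$ be a guided iteration, let $\kappa<\lambda$, and let $\dot W_\zeta$, $\zeta<\kappa$, be $P_{\omega_1}$-names for nonprincipal ultrafilters on $\omega$. There is a guided iteration $\mathbf P'\succeq\mathbf P$, with each $I'_\alpha\setminus I_\alpha$ countable, that adds a set splitting every member of every $W_\zeta$.*

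Here $W_\zeta$ is evaluated in the smaller model $M_{\omega_1}$.

*Proof.* Let $I'_\alpha$ be the disjoint union of $I_\alpha$ and a copy of $\omega$, and let $z_\alpha$ be the generic function on that copy.

By recursion on $\alpha<\omega_1$ we define $P'_\alpha$, together with a $P_\alpha$-name for a graded space $(\Omega_\alpha,h_\alpha)$ with underlying set $\alpha\times\omega$. The space belongs to the smaller model $M_\alpha$. Its colouring
$$\chi_\alpha(\beta,k)=z_\beta(k)$$
belongs to the larger model $M'_\alpha$. The following statements will be forced.

1. For $\gamma<\alpha$, $\Omega_\gamma$ is an open subspace of $\Omega_\alpha$, and $h_\alpha$ is constant on all but finitely many fibres of $h_\gamma$.
2. $\chi_\alpha$ is faithful over $M_\alpha$.
3. If $\alpha\ge1$, then $\{n:h_\alpha(0,n)=k\}\notin W_\zeta$ for all $k<\omega$ and $\zeta<\kappa$.

For $\alpha=0$ the space is empty and all three statements are trivial.

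**Successor steps.** We shall choose an ordinal $\xi_\alpha<\lambda$ in $V$. Given this choice, apply Proposition 5.1 to $M_\alpha\subseteq M'_\alpha$, with $\xi=\xi_\alpha$ and $v_k=(\alpha,k)$. This defines the new guide at $\alpha$, and we put $(\Omega_{\alpha+1},h_{\alpha+1})=(\Omega_\alpha^+,h_\alpha^+)$. Then (2) holds. So does (1), because $h_{\alpha+1}$ is constant on every fibre of $h_\alpha$.

It remains to choose $\xi_\alpha$ so that (3) holds at $\alpha+1$. For $\alpha=0$ any choice works, since $h_1(0,n)=n$.

Let $\alpha\ge1$. The blocks $O_i\subseteq\Omega_\alpha$ do not depend on $\xi_\alpha$. Define $g\in M_{\alpha+1}$ by
$$g(n)=\ell_\alpha(2i+1)\qquad\text{when }(0,n)\in O_i.$$
Each $O_i$ is a finite union of fibres of $h_\alpha$. So by (3), the image ultrafilter $g(W_\zeta)=\{Y:g^{-1}[Y]\in W_\zeta\}$ is nonprincipal. By (D1), for each $\zeta$ and $k$ there is at most one $\xi$ with $D_{k,\xi}\in g(W_\zeta)$.

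Since $P_{\omega_1}$ is ccc, this $\xi$ has only countably many possible values for each pair $(\zeta,k)$. As $\max(\kappa,\aleph_0)<\lambda$, we can choose $\xi_\alpha<\lambda$ such that
$$\Vdash_{P_{\omega_1}}\ D_{k,\xi_\alpha}\notin\dot g(\dot W_\zeta)\qquad\text{for all }k<\omega\text{ and }\zeta<\kappa.$$
Now $h_{\alpha+1}(0,n)=\mu_{\xi_\alpha}(g(n))$, so (5.1) gives (3).

**Limit steps: the space.** Let $\delta<\omega_1$ be a limit ordinal, and let $P'_\delta$ be the direct limit. In $M_\delta$, give $\Omega_\delta=\bigcup_{\gamma<\delta}\Omega_\gamma$ the topology in which every $\Omega_\gamma$ is an open subspace. This topology is Hausdorff.

Fix an enumeration of $\Omega_\delta$ and a sequence $1\le\gamma_0<\gamma_1<\cdots$ cofinal in $\delta$. Put $K_{-1}=\emptyset$. Recursively choose a finite union $K_n$ of fibres of $h_{\gamma_n}$ that includes:

* $K_{n-1}$;
* those of the first $n$ points of $\Omega_\delta$ that lie in $\Omega_{\gamma_n}$;
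* for each $j<n$, every fibre of $h_{\gamma_j}$ on which $h_{\gamma_n}$ is not constant.

This is possible because, by (1), the listed sets have compact union in $\Omega_{\gamma_n}$. Define $h_\delta(m)=\min\{n:m\in K_n\}$. Its fibres $K_n\setminus K_{n-1}$ are compact and open. Statement (3) follows from (3) at the stages $\gamma_n$.

By construction, for $j\le n$ each fibre of $h_{\gamma_j}$ is either included in $K_n$ or disjoint from it. Given $\gamma<\delta$, let $j$ be least with $\gamma\le\gamma_j$. Then $K_{j-1}$ is a compact subset of $\Omega_\gamma$. So all but finitely many fibres of $h_\gamma$ miss $K_{j-1}$ and lie inside a single fibre of $h_{\gamma_j}$. The function $h_\delta$ is constant on each such fibre. This proves (1).

**Limit steps: faithfulness.** Suppose that $\bar e$, $\bar y$ and $X=\dot X[G_\delta]$ satisfy (F1)–(F3), where $\dot X$ is a $P_\delta$-name. Suppose that $a'\in G'_\delta$ forces that no member of $\dot X$ matches $\bar e$. Choose $\gamma<\delta$ with $a'\in P'_\gamma$ and $\bar y\in(\Omega_\gamma^*)^r$. Put $J=\{j:y_j=\infty\}$.

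Let $m\mapsto m^\circ$ be the map $\Omega^*_\delta\to\Omega^*_\gamma$ that fixes $\Omega_\gamma$ pointwise and sends everything else to $\infty$. It is continuous, since $\Omega_\gamma$ is open in $\Omega_\delta^*$ and its compact subsets are closed there. Call $\bar m\in(\Omega_\delta^*)^r$ *suitable* if:

* $\bar m^\circ$ is $(J,\bar e)$-consistent with respect to $h_\gamma$;
* $e_j=e_{j'}$ whenever $m_j=m_{j'}\in\Omega_\delta\setminus\Omega_\gamma$.

Suitability is defined in $M_\gamma$. Hence so is the set
$$X_0=\{\bar m^\circ:\bar m\text{ is suitable, and some }b\in P_\delta\text{ with }b\restriction\gamma\in G_\gamma\text{ forces }\bar m\in\dot X\}.$$

Every $\bar m\in X$ sufficiently close to $\bar y$ is suitable. Indeed, its coordinates outside $J$ lie in $\Omega_\gamma$, and its coordinates in $J$ avoid the finitely many fibres of $h_\gamma$ on which $h_\delta$ is not constant. Both requirements then follow from (F2). By continuity, $\bar y$ is in the closure of $X_0$.

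By (2) at $\gamma$, some $\bar m^\circ\in X_0$ matches $\bar e$. Let $\bar m$ and $b$ witness its membership in $X_0$. Choose $a''\in G'_\gamma$ below $a'$ and $b\restriction\gamma$ forcing that $\bar m^\circ$ matches $\bar e$. Then $a''\cup(b\restriction[\gamma,\delta))$ is a condition of $P'_\delta$.

The first coordinates of $b$ mention no index in any $I'_\beta\setminus I_\beta$. So we can strengthen this condition by setting $z_\beta(k)=e_j$ whenever $m_j=(\beta,k)$ with $\beta\ge\gamma$. Suitability ensures that these assignments agree with one another. The resulting condition extends $a'$ and forces that $\bar m$ belongs to $\dot X$ and matches $\bar e$. This contradiction proves (2).

**Conclusion.** Let $c=\{n:z_0(n)=1\}$, and let $A\in W_\zeta$. Then $A\in M_\alpha$ for some $\alpha$ with $1\le\alpha<\omega_1$. By (3), $h_\alpha$ is unbounded on $\{0\}\times A$. By (2) and Lemma 4.1, $c$ splits $A$. ∎

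## 7. Proof of the Main Theorem

Let $V^-$ be the given model of GCH. Add $\theta$ Cohen reals to obtain $V$. In $V$ we have $\lambda\le\mathfrak c=\theta=\theta^{<\theta}$, so Sections 2–6 apply. A family of subsets of $\omega$ is *centred* if all its finite intersections are infinite.

**The construction.** We build a $\preceq$-increasing sequence $\langle\mathbf P^\beta:\beta\le\theta\rangle$ of guided iterations. Start with any guided iteration in which all $I_\alpha$ are empty, and use Lemma 3.1 at limit stages. All the index sets, and hence all the posets, will have size at most $\theta$.

A *task for $\mathbf P^\beta$* is an array $\langle\dot B_{\zeta,\iota}:\zeta<\kappa,\ \iota<\rho\rangle$ of nice $P^\beta_{\omega_1}$-names for subsets of $\omega$, where $\kappa<\lambda$ and $\rho<\theta$, such that each family $\{\dot B_{\zeta,\iota}:\iota<\rho\}$ is forced to be centred. There are at most $\theta$ tasks for $\mathbf P^\beta$, and each remains a task for all later iterations. By the usual bookkeeping, we arrange that every task for every $\mathbf P^\beta$, $\beta<\theta$, is treated at some stage in $[\beta,\theta)$.

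To treat a task at stage $\beta$, choose $P^\beta_{\omega_1}$-names $\dot W_\zeta$ for nonprincipal ultrafilters including the families $\{\dot B_{\zeta,\iota}:\iota<\rho\}$. Then let $\mathbf P^{\beta+1}$ be given by Theorem 6.1.

Force with $P^\theta_{\omega_1}$, and write $M_\alpha$ for the intermediate models of $\mathbf P^\theta$. The final model $M_{\omega_1}$ is a ccc extension of $V^-$ in which $\mathfrak c=\theta$.

**Lower bounds.** The final model satisfies the following.

> $(*)$ If $\mathcal R\subseteq[\omega]^\omega$ has size less than $\theta$ and is a union of fewer than $\lambda$ centred families, then one set splits all members of $\mathcal R$.

Indeed, such a family is enumerated by a task for $\mathbf P^\theta$. This task mentions fewer than $\theta$ conditions. By Lemma 3.1 and the regularity of $\theta$, it is a task for some $\mathbf P^\beta$ with $\beta<\theta$. It was therefore treated.

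Applying $(*)$ to unions of singletons gives $\mathfrak r\ge\lambda$.

A base of a nonprincipal ultrafilter is centred, and no set splits all its members. So $(*)$ gives $\mathfrak u=\theta$.

Let $\mathcal J$ be an infinite maximal independent family. Consider the finite intersections of members of $\mathcal J$ and their complements, indexed by $\operatorname{Fn}(\mathcal J,2)$. By maximality, no set splits all of them. They form a countable union of centred families, since $|\mathcal J|\le\mathfrak c$ implies that $2^{\mathcal J}$ is separable. So $(*)$ gives $\mathfrak i=\theta$.

**The upper bound for $\mathfrak r$.** Let $R_{\alpha,\eta}$, $\eta\in\lambda^{<\omega}$, be the sets of Lemma 2.1 added at step $\alpha$. Every $X\subseteq\omega$ lies in some $M_\alpha$ with $\alpha<\omega_1$, and then fails to split some $R_{\alpha,\eta}$. Hence $\mathfrak r\le\aleph_1\cdot\lambda$, and so
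$$\mathfrak r=\lambda.$$

**The meagre ideal.** The functions $\ell_\alpha$, $\alpha<\omega_1$, form a dominating family. Since the iteration has finite support, $M_{\alpha+\omega}$ contains a Cohen real over $M_\alpha$. Choosing one for each $\alpha$ gives a nonmeagre set of size $\aleph_1$. Therefore $\operatorname{cof}(\mathcal M)=\max\{\mathfrak d,\operatorname{non}(\mathcal M)\}=\aleph_1$ (see [Bl] for the first equality).

**The value of $\mathfrak r_\sigma$.** For each $\alpha<\omega_1$ and each countably infinite $S\subseteq\lambda$ in $V^-$, choose $y_{\alpha,S}\in S^\omega$ that is Cohen generic over $M_{\alpha+1}$. Let $C_{\alpha,S}$ be an infinite pseudo-intersection of the decreasing sequence $\langle R_{\alpha,\,y_{\alpha,S}\restriction k}:k<\omega\rangle$.

Any sequence $\langle X_n:n<\omega\rangle$ of subsets of $\omega$ lies in some $M_\alpha$ with $\alpha<\omega_1$. By Lemma 2.1, $M_{\alpha+1}$ contains a function $\varphi$ that assigns to each $(n,\eta)$ an extension $\varphi(n,\eta)$ of $\eta$ such that $X_n$ does not split $R_{\alpha,\varphi(n,\eta)}$. By the ccc, there is a countably infinite $S\subseteq\lambda$ in $V^-$ with $\varphi[\omega\times S^{<\omega}]\subseteq S^{<\omega}$.

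By genericity, for each $n$ the sequence $y_{\alpha,S}$ extends some $\varphi(n,\eta)$. So no $X_n$ splits $C_{\alpha,S}$. It follows that
$$\lambda=\mathfrak r\le\mathfrak r_\sigma\le(\lambda^{\aleph_0})^{V^-}.$$
If $\operatorname{cf}\lambda>\omega$, the right side is $\lambda$. If $\operatorname{cf}\lambda=\omega$, the right side is $\lambda^+$, and $\mathfrak r_\sigma\ne\lambda$ because $\operatorname{cf}(\mathfrak r_\sigma)>\omega$. This completes the proof of the Main Theorem. ∎

The Corollary is the case $\lambda=\aleph_\omega$, $\theta=\aleph_{\omega+1}$, together with the theorem of Balcar and Simon. Taking $\theta=\aleph_{\omega+2}$ instead gives $\mathfrak d<\mathfrak r<\mathfrak r_\sigma<\mathfrak u$. Taking $\lambda=\aleph_1$ gives $\mathfrak r=\aleph_1$ with $\mathfrak u$ arbitrarily large.

These models separate $\mathfrak r$ from $\mathfrak r_\sigma$ only when $\operatorname{cf}(\mathfrak r)=\omega$. They do not decide whether $\aleph_1=\mathfrak r<\mathfrak r_\sigma$ is consistent.
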